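\documentclass[a4paper,10pt]{article}
\usepackage{indentfirst}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\hfill$\square$\end{trivlist}}
\newenvironment{definition}[1][Definition]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbf{E}}

\title{On bounded and automatic sequences satisfying the Riemann hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a Dirichlet series $\sum a_nn^{-s}$ with bounded coefficients and $a_1=1$ can satisfy the Riemann hypothesis only if it is an Euler product in mean square: the coefficient $a_n$ is approximated by a function of the small prime factors of $n$ times a completely multiplicative function. The statement is false if the critical line is replaced by any line to its right. For an automatic sequence whose support is not of density zero, we deduce that the series is exactly a Dirichlet $L$-function times a factor involving finitely many primes.
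\end{abstract}

\section{Introduction}

This article is about the role of multiplicativity in the Riemann hypothesis. In article \cite{Li}, the author shows that a completely multiplicative automatic sequence is, apart from a degenerate case, a Dirichlet character altered at one prime. In articles \cite{KLM} and \cite{BS}, the classification is extended to multiplicative automatic sequences and to multiplicative coefficient sequences of Mahler series. These works assume multiplicativity. We make an assumption on the zeros of $F(s)=\sum a_nn^{-s}$ instead, and we deduce multiplicativity from it.

Since the examples of \cite{DH}, it has been expected that a Dirichlet series cannot satisfy the Riemann hypothesis without some form of Euler product. In articles \cite{KK} and \cite{SW}, the authors confirm this for periodic coefficients: the series must be a Dirichlet polynomial times a single $L(s,\chi)$. In articles \cite{BT} and \cite{Rig}, the authors treat combinations of automorphic $L$-functions and of more general Euler products. In each case, the series is known in advance to be built from finitely many Euler products.

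We assume only that the coefficients are bounded and that $a_1=1$. Let $[n]_y$ be the largest divisor of $n$ with no prime factor greater than $y$. We prove (Theorem 1) that, if $F$ satisfies the Riemann hypothesis, then there is a completely multiplicative function $g$ of modulus $1$ such that
\begin{equation}\label{main}
\lim_{y\to\infty}\ \limsup_{x\to\infty}\frac1{\log x}\sum_{n\le x}\frac1n\left|a_n-a_{[n]_y}\,g\!\left(\frac n{[n]_y}\right)\right|^2=0.
\end{equation}
The approximating numbers are the coefficients of a series in the primes $p\le y$ multiplied by $\prod_{p>y}(1-g(p)p^{-s})^{-1}$. The small primes have to be set apart, as $(1-6^{-s})\zeta(s)$ shows. No functional equation is assumed. For an automatic sequence whose support is not of density zero, the conclusion becomes exact (Theorem 2): there is a Dirichlet character $\chi$ modulo some $q$ such that $a_{mn}=a_m\chi(n)$ for all $m$ and all $n$ coprime to $q$. Every other such sequence has $\gg T$ zeros up to height $T$ to the right of some line $\Re s=\sigma>1/2$. We do not classify the automatic sequences supported on a set of density zero.

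We first turn the Riemann hypothesis into a condition $Z$, which says that a power series with one variable for each prime has no zero in a polydisc. Second, we study what happens when the primes between $P$ and $2P$ are adjoined to the smaller ones. The main point is that Harnack's inequality remains valid, up to a small error, on the boundary of the polydisc. Third, we sum over dyadic $P$ and obtain \eqref{main} from a martingale. We then treat automatic sequences. Finally, we show that \eqref{main} can fail if $1/2$ is replaced by a larger number, or if boundedness is weakened to $a_n\ll_\varepsilon n^\varepsilon$.

\section{Definitions, notation and first propositions}

Unless otherwise stated, $(a_n)_{n\ge1}$ is a complex sequence with $a_1=1$ and $|a_n|\le K$, and $F(s)=\sum a_nn^{-s}$, where $s=\sigma+it$. The letter $p$ denotes a prime, and $\Omega(n)$ is the number of prime factors of $n$ counted with multiplicity. For a set $S$ of primes, $\langle S\rangle$ is the set of positive integers all of whose prime factors are in $S$. For a family $(z_p)$, we write $z(n)=\prod_pz_p^{v_p(n)}$, where $v_p$ is the $p$-adic valuation. The family $X=(X_p)$ consists of independent random variables, uniformly distributed on the unit circle.

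\begin{definition}
We say that $F$ is \emph{admissible} if there is a non-zero Dirichlet polynomial $\Pi$ such that $H=\Pi F$ extends holomorphically to $\sigma>1/2$ and has polynomial growth in each half-plane $\sigma\ge\sigma_0>1/2$. We then let $N(\sigma_0,T)$ be the number of zeros of $F$ with $\sigma>\sigma_0$ and $0<t\le T$.
\end{definition}

The factor $\Pi$ allows for finitely many poles, and also for the vertical progressions of poles of an automatic Dirichlet series.

\begin{definition}
We say that $F$ \emph{satisfies the Riemann hypothesis} if it is admissible and has only finitely many zeros in each half-plane $\sigma\ge\sigma_0>1/2$. We say that $F$ \emph{has the Bohr--Landau property} if it is admissible and, for every $\sigma>1/2$,
$$\int_{-T}^T|H(\sigma+it)|^2dt\ll_\sigma T\qquad\text{and}\qquad\liminf_{T\to\infty}\frac{N(\sigma,T)}T=0.$$
\end{definition}

The second name refers to \cite{BL}, where $N(\sigma,T)=o(T)$ is proved for $\zeta(s)$.

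\begin{definition}
For a finite set $S$ of primes, let $\Phi_S(z)=\sum_{n\in\langle S\rangle}a_nz(n)$; this converges absolutely when all $|z_p|<1$. The sequence satisfies \emph{condition $Z$} if $\Phi_S(z)\ne0$ whenever $S$ is finite and $|z_p|<p^{-1/2}$ for all $p\in S$.
\end{definition}

\begin{proposition}\label{RH}
If $F$ satisfies the Riemann hypothesis, then condition $Z$ holds.
\end{proposition}

\begin{proof}
We follow Littlewood's argument \cite[\S14.2]{Tit}. Fix $1/2<\sigma_0<\sigma_1<\sigma_2<1$. Choose $c\ge3$ with $\sum_{n\ge2}|a_n|n^{1-c}\le1/2$, so that $1/F(s)=\sum a'_nn^{-s}$ converges absolutely for $\sigma\ge c$. All the discs below are centred at $s_0=c+it$, with $t$ large.

The vertical translates of $\Pi$ lie in a compact family of non-zero entire functions. Hence $\Pi$ has $O(1)$ zeros in the disc of radius $c-\sigma_0$, and $|\Pi|\gg1$ on some circle of radius between $c-\sigma_1$ and $c-\sigma_0$. Let $Q$ be the monic polynomial whose roots are the poles of $F$ in that disc. Then $QF$ has neither zeros nor poles there. It is $t^{O(1)}$ on the disc of radius $c-\sigma_1$ by the maximum principle, and $|QF|\asymp1$ on the disc of radius $1$. By the Borel--Carath\'eodory inequality and the three circles theorem, $\log|QF|=o(\log t)$ on the disc of radius $c-\sigma_2$. Therefore $1/F(s)\ll_\varepsilon t^\varepsilon$ for $\sigma_2\le\sigma\le c$ and $t\ge t_0$. Now
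$$a'_n=\frac1T\int_T^{2T}\frac{n^{c+it}}{F(c+it)}\,dt+O\!\left(\frac{n^{c+1}}T\right).$$
Taking $T=t_0n^{c+1}$ and moving the segment to $\sigma=\sigma_2$, which is as close to $1/2$ as we wish, we get $a'_n\ll_\varepsilon n^{1/2+\varepsilon}$. So $\sum_{n\in\langle S\rangle}a'_nz(n)$ converges absolutely for $|z_p|<p^{-1/2}$, and its product with $\Phi_S(z)$ is $1$.
\end{proof}

\begin{proposition}\label{BLP}
If $F$ has the Bohr--Landau property, then condition $Z$ holds.
\end{proposition}

\begin{proof}
Let $F_X$, $\Pi_X$ and $H_X=\Pi_XF_X$ be obtained by multiplying the $n$-th coefficient by $X(n)$. By the Rademacher--Menshov theorem, these series almost surely converge for $\sigma>1/2$.

If $\tau$ is uniform in $[0,T]$, the pair $(H(s+i\tau),\Pi(s+i\tau))$ converges in law to $(H_X,\Pi_X)$ as $T\to\infty$, for the topology of locally uniform convergence on $\sigma>1/2$. This is the argument of \cite{Bag}, which we recall. Write $H=\sum c_nn^{-s}$ and $H_N=\sum c_n\psi(n/N)n^{-s}$, where $\psi$ is smooth, compactly supported and equal to $1$ near $0$. With $H_N$ in place of $H$, the claim is the Kronecker--Weyl theorem. By Mellin inversion, for $s$ in a compact subset of $\sigma>\sigma_0>1/2$,
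$$|H(s+i\tau)-H_N(s+i\tau)|\ll N^{\sigma_0-\sigma}\int_{\mathbf R}\frac{|H(\sigma_0+i\tau+iu)|}{1+u^2}\,du .$$
The mean of the integral over $\tau\in[0,T]$ is bounded. The twist of $H_N$ tends to $H_X$ in probability, so the claim follows on letting $N\to\infty$.

Suppose that $F_X$ has a zero in $\sigma>1/2$ with positive probability. Then there is a closed disc $D$ in this half-plane such that, with positive probability, $H_X\Pi_X\neq0$ on $\partial D$ and $H_X$ has more zeros in $D$ than $\Pi_X$. By Rouch\'e's theorem, this is an open condition. So $F$ vanishes in $D+i\tau$ for a set of $\tau$ of positive lower density, and $N(\sigma,T)\gg T$ for some $\sigma>1/2$, a contradiction.

Hence some $F_X$ converges and has no zero for $\sigma>1/2$. A convergent Dirichlet series has polynomial growth, so Proposition \ref{RH} applies to $(a_nX(n))$. Condition $Z$ for this sequence is the same as for $(a_n)$.
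\end{proof}

\begin{definition}
Let $k\ge2$. The \emph{descendants} of a sequence $(u_n)_{n\ge0}$ are the sequences $(u_{k^in+r})_{n\ge0}$ with $i\ge0$ and $0\le r<k^i$. The sequence is \emph{$k$-automatic} if it has finitely many descendants. The term $u_0$ plays no part in its Dirichlet series.
\end{definition}

The next proposition rests on the matrix identity of \cite{AMP}.

\begin{proposition}\label{adm}
If $(a_n)$ is automatic, then $F$ is admissible, with $\int_{-T}^T|H(\sigma+it)|^2dt\ll_\sigma T$ for all $\sigma>1/2$.
\end{proposition}

\begin{proof}
Let $A_n$ be the column of the $n$-th terms of all the descendants. There are matrices $M_r$ with $A_{kn+r}=M_rA_n$; let $M=M_0+\dots+M_{k-1}$. The coefficients of $(I-k^{-s}M)\sum_{n\ge1} A_nn^{-s}$ have sum zero on each interval $[kn,kn+k)$ with $n\ge1$. Multiplying by the adjugate matrix, we see that the coefficients $c_n$ of $H=\det(I-k^{-s}M)F$ have bounded partial sums. So $H$ converges for $\sigma>0$, and $F$ is admissible.

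The sum $\sum_{n\le T}c_nn^{-s}$ contributes $O_\sigma(T)$ to the integral, by the mean value theorem for Dirichlet polynomials. The remainder is $s\int_T^\infty C(u)u^{-s-1}du$ with $C$ bounded, and it contributes $O_\sigma(T^{2-2\sigma})$ by Plancherel's theorem.
\end{proof}

\section{The primes between $P$ and $2P$}

In this section, we show that a dyadic block of primes acts almost as a contraction on the series formed with the smaller primes. The parameter $P$ is large in terms of $K$, the implied constants may depend on $K$, and $B$ is the set of primes in $(P,2P]$. We often use Carath\'eodory's inequality: if $L(\xi)=\sum_{j\ge1}L_j\xi^j$ has real part at most $M$ for $|\xi|<R$, then $|L_j|\le2MR^{-j}$.

\begin{proposition}\label{one}
Let $(c_d)_{d\in\langle B\rangle}$ satisfy $c_1=1$ and $|c_d|\le K$. If $\sum c_dz(d)\ne0$ whenever all $|z_p|<p^{-1/2}$, then
$$\sum_{p\in B}\frac{(|c_p|-1)_+}p\ll P^{-1/4}.$$
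\end{proposition}

\begin{proof}
Let $B'$ be the set of $p\in B$ with $|c_p|>1$. Let $f(\xi)$ be the value of the series at $z_p=\xi\,\overline{c_p}/(p|c_p|)$ for $p\in B'$ and $z_p=0$ otherwise. For $|\xi|\le\sqrt P$, the function $f$ has no zero, and
$$\log|f(\xi)|\le\log K-\sum_{p\in B'}\log\left(1-\frac{|\xi|}p\right)\le|\xi|\sum_{p\in B'}\frac1p+O(1)\ll\sqrt P .$$
By Carath\'eodory's inequality, $\log f(\xi)=\xi\sum_{p\in B'}|c_p|/p+O(1)$ at $\xi=P^{1/4}$. We conclude by comparing the two formulas.
\end{proof}

We now bring in the smaller primes, through a second variable $w$. Put
$$\ell=\log P,\qquad \Lambda=\ell^{1/4},\qquad \xi_0=\ell^{3/4},\qquad \eta=\Lambda/\xi_0=\ell^{-1/2},\qquad R=P^{1/3}.$$
In the next proposition, the absence of zeros is known only for $|w|<1$. Nevertheless, the values of $A$ at $0$ and at $1$ are related as if $A$ were holomorphic, with real part at most $1$, in a larger disc.

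\begin{proposition}\label{harnack}
Let $\Psi(\xi,w)$ be holomorphic on a neighbourhood of $\{|\xi|\le R,\ |w|\le5/4\}$, with $\Psi(0,0)=1$. Suppose that
\begin{itemize}
\item[(a)] $\Psi(\xi,w)\ne0$ for $|\xi|\le R$ and $|w|<1$;
\item[(b)] $\log|\Psi(\xi,w)|\le|\xi|+\Lambda$ for $|\xi|\in\{0,\xi_0,R\}$ and $|w|\le5/4$;
\item[(c)] $\log|\Psi(0,1)|\ge-\Lambda$.
\end{itemize}
Put $A(w)=\partial_\xi\Psi(0,w)/\Psi(0,w)$. Then there is a holomorphic function $J$ on $|w|<11/10$ such that $\Re J\ge0$ and
$$1-A(w)=J(w)+O(\eta)\qquad\text{for }w=0\text{ and }w=1.$$
\end{proposition}

\begin{proof}
We first show that $\log\Psi$ is almost linear in $\xi$. Harnack's inequality for $\Lambda-\log|\Psi(0,w)|$ gives $\log|\Psi(0,w)|\ge-2\Lambda$ for $|w|\le1/2$. By (a), (c) and Hurwitz's theorem, $\Psi(\xi,1)\ne0$ for $|\xi|<R$. For $|w|<1$ or $w=1$, let $L(\xi,w)$ be the branch of $\log(\Psi(\xi,w)/\Psi(0,w))$ that vanishes at $\xi=0$. If $|w|\le1/2$ or $w=1$, then $\Re L\le R+3\Lambda\le 2R$ for $|\xi|<R$, and therefore
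\begin{equation}\label{lin}
L(\pm\xi_0,w)=\pm\xi_0A(w)+O(\xi_0^2/R).
\end{equation}

Next, consider $\Theta(w)=\Psi(\xi_0,w)\Psi(-\xi_0,w)$. The linear terms in \eqref{lin} cancel, so $\Theta(w)-\Psi(0,w)^2$ is $O(P^{-1/4})$ for $|w|\le1/2$. By (b), it is at most $P^{o(1)}$ for $|w|\le5/4$. By the three circles theorem, it is $O(1)$ for $|w|\le6/5$. Using \eqref{lin} again for the lower bound, we obtain
\begin{equation}\label{theta}
\log|\Theta(w)|\le3\Lambda\quad\text{for }|w|\le6/5,\qquad\log|\Theta(w)|\ge-3\Lambda\quad\text{for }w=0,1.
\end{equation}

Choose $r\in(11/10,6/5)$ such that $\Theta$ has no zero on $|w|=r$. Let $\beta$ be the Blaschke product of the disc $|w|<r$ formed with the zeros of $\Psi(\xi_0,\cdot)$. By (b) and the maximum principle, we can write
$$\Psi(\xi_0,w)=\beta(w)\exp\big(\xi_0+\Lambda-\xi_0J(w)\big),\qquad\Re J\ge0\quad(|w|<r).$$
Multiplying $\beta$ by a constant of modulus $1$, we arrange that $\Im J(0)=-\Im A(0)$. Since $\beta$ divides $\Theta$, the first part of \eqref{theta} gives $|\Theta|\le e^{3\Lambda}|\beta|$ in the disc. The second part then gives $e^{-6\Lambda}\le|\beta(w)|\le1$ for $w=0,1$. At these two points, $\log|\Psi(\xi_0,w)|=\xi_0\Re A(w)+O(\Lambda)$ by \eqref{lin}. This proves the real part of the assertion.

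For the imaginary part, we use Backlund's lemma \cite[\S9.4]{Tit}. If $f$ is holomorphic on $|w|\le11/10$, satisfies $|f|\le e^M|f(0)|$, and has no zero on $[0,1]$, then the increment of $\arg f$ along $[0,1]$ is $O(M+1)$. Indeed, we may suppose $f(0)=1$, and Jensen's formula for $f(w)+\overline{f(\overline w)}$ shows that $\Re f$ vanishes $O(M+1)$ times on $[0,1]$. Thus the increments of $\arg\beta$ and of $\arg\Psi(0,\cdot)$ are $O(\Lambda)$. The function $L(\xi_0,\cdot)$ is continuous on $[0,1]$. Computing the increment of $\arg\Psi(\xi_0,\cdot)$ once from \eqref{lin} and once from the factorization, we find
$$\xi_0\Im\big(A(1)-A(0)\big)=-\xi_0\Im\big(J(1)-J(0)\big)+O(\Lambda).$$
Hence $\Im J(1)=-\Im A(1)+O(\eta)$.
\end{proof}

From here to the end of Section 5, the sequence $(a_n)$ satisfies condition $Z$. Let $g$ be the completely multiplicative function with $g(p)=a_p/|a_p|$ if $a_p\ne0$ and $g(p)=1$ otherwise. Put
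$$\lambda=\sum_{p\in B}\frac1p\asymp\frac1\ell,\qquad\delta=\frac1\lambda\sum_{p\in B}\frac{(1-|a_p|)_+}p,\qquad\langle u,u'\rangle=\frac1\lambda\sum_{p\in B}\frac{u_p\overline{u'_p}}p\quad(u,u'\in\mathbf C^B),$$
and let $\|\cdot\|$ be the associated norm. For the vectors $\mathbf a=(a_p)_{p\in B}$ and $\mathbf g=(g(p))_{p\in B}$, Proposition \ref{one} gives
\begin{equation}\label{avec}
\langle\mathbf a,\mathbf g\rangle=1-\delta+O(\eta),\qquad\|\mathbf a\|\le\frac{1+\|\mathbf a\|^2}2\le1-\frac\delta2+O(\eta).
\end{equation}
Let $S$ be the set of primes up to $P$. For $d\in\langle B\rangle$ and $|w|<\sqrt2$, we define
$$\varphi_d(w)=\sum_{m\in\langle S\rangle}\frac{a_{dm}X(m)}{\sqrt m}\,w^{\Omega(m)},\qquad\varphi_d=\varphi_d(1).$$
If $\tau_j$ denotes the $j$-fold divisor function, orthogonality of the $X(m)$ gives
\begin{equation}\label{mom}
\E|\varphi_d|^{2j}\le K^{2j}\sum_{m\in\langle S\rangle}\frac{\tau_j(m)^2}m\ll_j\ell^{j^2}.
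\end{equation}

\begin{proposition}\label{block}
Outside an event of probability $O(\ell^{-10})$, we have $\varphi_1\ne0$, and the vector $\alpha=(\varphi_p/\varphi_1)_{p\in B}$ satisfies
$$\|\alpha\|^2\le1-\frac\delta{42}+O(\eta),\qquad|\langle\alpha,\mathbf g\rangle-1|\ll\delta+\eta .$$
\end{proposition}

\begin{proof}
We first define the event. Let $M_d=\max_{|w|\le5/4}|\varphi_d(w)|$. Up to a constant, $M_d^2$ is at most the mean of $|\varphi_d(w)|^2$ on $|w|=4/3$, so
$$\E M_d^2\ll\prod_{p\le P}\left(1-\frac{16}{9p}\right)^{-1}\ll\ell^2 .$$
For $\rho\in\{0,\xi_0,R\}$, put $t_p=\rho/(\lambda p)$ and $U_\rho=\prod_{p\in B}(1-t_p)\sum_{d\in\langle B\rangle}t(d)M_d^2$. Then $\E U_\rho\ll\ell^2$ and $U_0=M_1^2$. We require that
\begin{equation}\label{good}
U_0,U_{\xi_0},U_R\le\ell^{12},\qquad\max_{p\in B}|\varphi_p|\le P^{1/25},\qquad|\varphi_1|\ge e^{-\Lambda}.
\end{equation}
The first two requirements fail with probability $O(\ell^{-10})$, by Markov's inequality and by \eqref{mom} with $j=25$.

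For the third, suppose that $M_1\le\ell^6$. Since $\varphi_1(0)=1$, the function $\varphi_1(w)$ has $O(\log\ell)$ zeros $\omega$ in $|w|<6/5$. Dividing by the factors $w-\omega$ and using Harnack's inequality, we get
$$\big(-\log|\varphi_1(w)|\big)_+\ll\log\ell+\sum_\omega\log\frac3{|w-\omega|}\qquad(|w|=1).$$
The $L^{44}$ norm of the right side on the unit circle is $O(\log\ell)$. Hence $|\varphi_1(w)|<e^{-\Lambda}$ only on a part of the circle of measure $O(\ell^{-10})$. Multiplying all the $X_p$ by the same $w$ of modulus $1$ preserves their law and preserves $M_1$, and it replaces $\varphi_1(1)$ by $\varphi_1(w)$. So \eqref{good} holds with probability $1-O(\ell^{-10})$.

Now fix $X$ satisfying \eqref{good}; in particular $|\alpha_p|\le P^{1/20}$. Take any $u\in\mathbf C^B$ with $\|u\|\le1$ and $\max|u_p|\le P^{1/10}$, and let
$$\Psi(\xi,w)=\sum_{d\in\langle B\rangle}\left(\frac\xi\lambda\right)^{\Omega(d)}\frac{\overline{u(d)}}d\,\varphi_d(w).$$
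This is $\Phi_{S\cup B}$ at the point with $z_p=wX_p/\sqrt p$ for $p\in S$ and $z_p=\xi\overline{u_p}/(\lambda p)$ for $p\in B$. If $|\xi|\le R$, the latter coordinates are $O(\ell P^{-17/30})$. So condition $Z$ gives hypothesis (a) of Proposition \ref{harnack}. For $|\xi|=\rho$ and $|w|\le 5/4$, the Cauchy--Schwarz inequality gives
$$|\Psi(\xi,w)|^2\le U_\rho\prod_{p\in B}(1-t_p)^{-1}(1-t_p|u_p|^2)^{-1}\ll\ell^{12}e^{2\rho},$$
because $\sum t_p(1+|u_p|^2)\le2\rho$ and $\sum t_p^2(1+|u_p|^4)\ll R^2P^{-4/5}\ell\ll1$. This gives (b), and (c) is part of \eqref{good}. Here $A(0)=\langle\mathbf a,u\rangle$ and $A(1)=\langle\alpha,u\rangle$.

By the inequalities of Harnack and Carath\'eodory, the function $J$ of Proposition \ref{harnack} satisfies
$$\Re J(1)\ge\frac1{21}\Re J(0),\qquad|J(1)-J(0)|\le20\Re J(0).$$
With $u=\mathbf g$, the second inequality and \eqref{avec} give $|\langle\alpha,\mathbf g\rangle-1|\ll\delta+\eta$. The first inequality gives $\Re\langle\alpha-\mathbf a/21,u\rangle\le20/21+O(\eta)$ for all our vectors $u$. If $\|\alpha-\mathbf a/21\|\ge1/2$, we may take for $u$ the unit vector in the direction of $\alpha-\mathbf a/21$. In all cases, therefore, $\|\alpha-\mathbf a/21\|\le20/21+O(\eta)$. By \eqref{avec}, we get $\|\alpha\|\le1-\delta/42+O(\eta)$, and the same bound follows for $\|\alpha\|^2$.
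\end{proof}

\section{Bounded sequences satisfying condition $Z$}

In this section, we put the dyadic blocks together. Either the contractions accumulate and the sequence is null, or they are summable and the large primes act multiplicatively.

\begin{definition}
We say that $(a_n)$ is \emph{null} if $\sum_{n\le x}|a_n|^2/n=o(\log x)$.
\end{definition}

\begin{proposition}\label{global}
The relation \eqref{main} holds. If $(a_n)$ is not null, then also $\sum_p|a_p-g(p)|/p<\infty$.
\end{proposition}

\begin{proof}
Let $(e_p)$ be independent random integers, where $e_p=i$ with probability $(1-1/p)p^{-i}$ for $i\ge0$. Put $D_P=\prod_{p\le P}p^{e_p}$ and $W_P=\prod_{p\le P}(1-1/p)^{-1}\asymp\log P$. The variable $D_P$ takes each value $m\in\langle S\rangle$ with probability $1/(mW_P)$. Let
$$b_n=a_n\overline{g(n)},\qquad\Delta(m)=\sum_{p\in B}\frac{b_{pm}-b_m}p .$$
By Parseval's identity,
$$\E|\varphi_d|^2=W_P\,\E|b_{dD_P}|^2,\qquad\E\bigg|\sum_{p\in B}\frac{\overline{g(p)}\varphi_p-\varphi_1}p\bigg|^2=W_P\,\E|\Delta(D_P)|^2 .$$
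By \eqref{mom} with $j=2$, the exceptional event of Proposition \ref{block} contributes $O(\ell^{-3})$ to each $\E|\varphi_d|^2$. Outside this event, $\sum_{p\in B}|\varphi_p|^2/p=\lambda\|\alpha\|^2|\varphi_1|^2$, and the sum in the second identity is $\lambda(\langle\alpha,\mathbf g\rangle-1)\varphi_1$. Hence
\begin{equation}\label{two}
\sum_{p\in B}\frac{\E|b_{pD_P}|^2}p\le\lambda\left(1-\frac\delta{42}\right)\E|b_{D_P}|^2+O(\lambda\eta),\qquad\|\Delta(D_P)\|_{L^2}\ll\lambda(\delta+\eta).
\end{equation}

The quotient $D_{2P}/D_P$ is independent of $D_P$. It equals $1$ with probability $1-\lambda+O(\lambda^2)$, equals a given $p\in B$ with probability $(1+O(\lambda))/p$, and is composite with probability $O(\lambda^2)$. Take $P=2^j$, write $\lambda_j,\delta_j$ for $\lambda,\delta$, and put $Y_j=b_{D_P}$. Then \eqref{two} becomes
$$\E|Y_{j+1}|^2\le\left(1-\frac{\lambda_j\delta_j}{42}\right)\E|Y_j|^2+O(j^{-3/2}),\qquad\big\|\E[Y_{j+1}-Y_j\mid D_{2^j}]\big\|_{L^2}\ll\lambda_j\delta_j+j^{-3/2}.$$
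If $\sum\lambda_j\delta_j=\infty$, the first inequality shows that $Y_j\to0$ in $L^2$. Otherwise, the second shows that the series $\sum_j\E[Y_{j+1}-Y_j\mid D_{2^j}]$ converges absolutely in $L^2$. Subtracting its partial sums from $Y_j$ leaves a martingale, which is bounded in $L^2$ and therefore converges. In both cases, $Y_j$ converges in $L^2$.

If $2^j\le y<2^{j+1}$, then $D_y\ne D_{2^j}$ with probability $O(1/j)$. So $b_{D_y}$ converges in $L^2$ as $y\to\infty$. For $x\ge y$, the sum in \eqref{main} is
$$\sum_{n\le x}\frac{|b_n-b_{[n]_y}|^2}n\le W_x\,\E|b_{D_x}-b_{D_y}|^2,$$
and \eqref{main} follows.

In the same way, $\sum_{n\le x}|a_n|^2/n\le W_x\E|b_{D_x}|^2$. If $(a_n)$ is not null, we must therefore have $\sum\lambda_j\delta_j<\infty$, that is, $\sum_p(1-|a_p|)_+/p<\infty$. Since $|a_p-g(p)|=\big||a_p|-1\big|$, Proposition \ref{one} completes the proof.
\end{proof}

The relation \eqref{main} says little about an individual coefficient. The following proposition does.

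\begin{proposition}\label{fixed}
If $(a_n)$ is not null, then $\sum_p|a_{pm}-a_pa_m|^2/p<\infty$ for every $m\ge1$.
\end{proposition}

\begin{proof}
Let $S'$ be the set of prime factors of $m$. By condition $Z$, the function $\Phi_{S'}$ is bounded away from $0$ on the polydisc $|z_p|\le1/p$, $p\in S'$. For $d$ coprime to $m$, the functions
$$c_d(z)=\Phi_{S'}(z)^{-1}\sum_{n\in\langle S'\rangle}a_{dn}z(n)$$
are holomorphic and uniformly bounded there, with $c_1=1$ and $c_d(0)=a_d$. For each $z$ in the polydisc and each large $P$, they satisfy the hypothesis of Proposition \ref{one}, again by condition $Z$. So $\sum_{p\nmid m}(|c_p(z)|^2-1)_+/p$ is bounded uniformly in $z$. Averaging over the distinguished boundary of the polydisc, we have
$$\int|c_p-a_p|^2=\int|c_p|^2-|a_p|^2\le\int(|c_p|^2-1)_++1-|a_p|^2 .$$
By Proposition \ref{global}, it follows that $\sum_{p\nmid m}p^{-1}\int|c_p-a_p|^2<\infty$. Finally, $a_{pm}-a_pa_m$ is the coefficient of $z(m)$ in $(c_p-a_p)\Phi_{S'}$, so $|a_{pm}-a_pa_m|^2\ll_m\int|c_p-a_p|^2$.
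\end{proof}

\section{Classification of automatic sequences satisfying condition $Z$}

In this section, $(a_n)$ is $k$-automatic, satisfies condition $Z$ and is not null. We find a Dirichlet character attached to it, and then remove all the exceptional sets.

We use the following classical facts \cite{Cob}. An automatic sequence has $O(n)$ subwords of length $n$. Each of its letters has a logarithmic density, and a letter of logarithmic density zero occurs $O(x^{1-\kappa})$ times up to $x$, for some $\kappa>0$. Periodic sequences are $k$-automatic, and so are sums and products of $k$-automatic sequences.

\begin{definition}
A set of primes is \emph{thin} if the sum of its reciprocals converges. For a bounded sequence $u$, we put $\|u\|_*=\limsup_{x\to\infty}(\log x)^{-1}\sum_{1\le n\le x}|u_n|/n$. We say that $u$ is \emph{limit periodic} if it is a limit of periodic sequences for this seminorm.
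\end{definition}

We also use two results on a multiplicative function $f$ with $|f|\le1$. Such a function is called strongly aperiodic if $\min_{|t|\le x}\sum_{p\le x}(1-\Re f(p)\chi(p)p^{-it})/p\to\infty$ for every Dirichlet character $\chi$.
\begin{itemize}
\item If $f$ is strongly aperiodic, and $u$ takes finitely many values and has $O(n)$ subwords of length $n$, then $\sum_{n\le x}u_nf(n)/n=o(\log x)$ (\cite{FH}, Theorem 1.1 and the first remark after Theorem 1.2).
\item If all the $f(p)$ are $d$-th roots of unity and $f$ is not strongly aperiodic, then $\sum_p(1-\Re f(p)\overline{\chi(p)})/p<\infty$ for some Dirichlet character $\chi$ (\cite{Fra}, Proposition 6.1).
\end{itemize}

Since $(a_n)$ takes finitely many values, Propositions \ref{global} and \ref{fixed} show that, for each $m$,
\begin{equation}\label{thin}
a_p=g(p)\quad\text{and}\quad a_{pm}=a_pa_m\qquad\text{for all $p$ outside a thin set.}
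\end{equation}

\begin{proposition}\label{char}
There is a Dirichlet character $\chi$ such that $a_p=\chi(p)$ outside a thin set. Moreover, $(a_n)$ is limit periodic.
\end{proposition}

\begin{proof}
Suppose that $a_p=\gamma$ on a set of primes which is not thin. By \eqref{thin}, we have $|\gamma|=1$, and multiplication by $\gamma$ preserves the finite set of values of the sequence. So $\gamma$ is a root of unity. The relation \eqref{main} is not affected if we change $g$ on a thin set, because the integers divisible by a prime $p>y$ of this set have upper density tending to $0$ as $y\to\infty$. We may therefore assume that all the $g(p)$ are $d$-th roots of unity for some $d$.

By \eqref{main}, the sequence $b=a\overline g$ is a limit for $\|\cdot\|_*$ of the periodic sequences $u_n=b_{\gcd(n,Q)}$, where $Q$ is a large power of $\prod_{p\le y}p$. As $b$ is not null, we can choose $u$ such that
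$$\sum_{n\le x}\frac{a_n\overline{u_n}\,\overline{g(n)}}n=\sum_{n\le x}\frac{b_n\overline{u_n}}n\ne o(\log x).$$
The sequence $a\overline u$ is automatic, so $\overline g$ is not strongly aperiodic. Hence there is a Dirichlet character $\chi$ with $\sum_p(1-\Re g(p)\overline{\chi(p)})/p<\infty$. Both functions take finitely many values, so they agree outside a thin set of primes.

Changing $g$ once more, we may assume that $g(p)=\chi(p)$ for all $p$ not dividing the modulus of $\chi$. Then $g$ is limit periodic, and so is $a=bg$.
\end{proof}

\begin{proposition}\label{per}
There is an integer $h\ge1$ with the following property. Every residue class modulo a power of $k$ contains a class $r\bmod k^i$ such that $(a_{k^in+r})_n$ agrees with an $h$-periodic sequence for all but $O(x^{1-\kappa})$ integers $n\le x$, where $\kappa>0$.
\end{proposition}

\begin{proof}
Since $a$ has finitely many descendants, it is enough to show that each descendant $u$ has a descendant at distance $0$ from a periodic sequence. Replacing $u$ by one of its descendants having the fewest descendants, we may suppose that all the descendants of $u$ are descendants of each other.

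For an automatic sequence $w$, the existence of logarithmic densities gives
\begin{equation}\label{split}
\|w\|_*=k^{-i}\sum_{0\le r<k^i}\|(w_{k^in+r})_n\|_* .
\end{equation}
In particular, $u$ is limit periodic, like $a$. Let $v$ be periodic with $\|u-v\|_*<\varepsilon$. For $i$ large, all the sequences $(v_{k^in+r})_n$ have a period coprime to $k$. By \eqref{split}, some descendant of $u$ is within $\varepsilon$ of a sequence with period coprime to $k$. By finiteness, one descendant $u'$ has this property for every $\varepsilon>0$.

The sequence $u'$ is a descendant of both $(u'_{kn})_n$ and $(u'_{kn+1})_n$. Iterating these two relations until the exponents agree, we find $j\ge1$, $r\equiv0$ and $r'\equiv1\pmod k$ such that
$$u'_n=u'_{k^jn+r}=u'_{k^jn+r'}\qquad\text{for all }n.$$
Put $h'=|r-r'|\ge1$. If $v$ has a period coprime to $k$ and $\|u'-v\|_*<\varepsilon$, then
$$\|(v_{n+h'}-v_n)_n\|_*=\|(v_{k^jn+r}-v_{k^jn+r'})_n\|_*\le2k^j\varepsilon .$$
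Letting $\varepsilon\to0$, we obtain $\|(u'_{n+h'}-u'_n)_n\|_*=0$. So all the shifts of $v$ by multiples of $h'$ are within $\varepsilon$ of $u'$, and so is their average, which is $h'$-periodic. The $h'$-periodic sequences form a finite-dimensional space on which $\|\cdot\|_*$ is a norm. Hence one of them is at distance $0$ from $u'$.
\end{proof}

\begin{proposition}\label{exact}
Let $q$ be a common multiple of $k$, $h$ and the modulus of $\chi$. Then $a_{mn}=a_m\chi(n)$ for all $m\ge1$ and all $n$ coprime to $q$.
\end{proposition}

\begin{proof}
Fix $m$, and let $m_0$ be its largest divisor composed of primes dividing $k$. Choose $j$ with $km_0\mid k^j$. Proposition \ref{per}, applied to the class $m\bmod k^j$, gives a subclass $r\bmod k^i$. The congruence $mr'\equiv r\pmod{k^i}$ has a solution, and necessarily $r'\equiv1\pmod k$. By the Chinese remainder theorem, we can take $r'$ coprime to $q$.

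When $n'\equiv r'\pmod{k^iq}$, the integer $mn'$ stays in one class modulo $k^ih$, which is contained in $r\bmod k^i$. So there is a constant $\gamma$ such that $a_{mn'}=\gamma$ for all but $O(x^{1-\kappa})$ of these $n'\le x$.

Let $n$ be coprime to $q$. By Dirichlet's theorem, the set of primes $p$ with $np\equiv r'\pmod{k^iq}$ is not thin. By the preceding paragraph, \eqref{thin} and Proposition \ref{char}, all of them outside a thin set satisfy
$$\gamma=a_{mnp}=a_{mn}\chi(p)=a_{mn}\overline{\chi(n)}\chi(r').$$
Thus $a_{mn}\overline{\chi(n)}$ does not depend on $n$, and it equals $a_m$.
\end{proof}

\section{Necessity of the hypotheses}

In this section, we give two examples, which show that \eqref{main} needs both the critical line and the boundedness of the coefficients.

\begin{proposition}\label{ex1}
For every $\theta>1/2$, there is a sequence with values in $\{-1,0,1\}$ and $a_1=1$ such that $F$ converges for $\sigma>1/2$ and has no zero for $\sigma\ge\theta$, but \eqref{main} fails for every $g$ of modulus $1$.
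\end{proposition}

\begin{proof}
Fix $0<\kappa<\min(1,2\theta-1)$. Let $\mathcal R$ be the set of $n\ge2$ with no prime factor greater than $n^\kappa$, and let $(\epsilon_n)$ be independent random signs. For an integer $x$, the sum $\sum_{n\in\mathcal R,\,n\le x}\epsilon_nz(n)$ is a polynomial of degree at most $\log_2x$ in at most $x^\kappa$ variables. Up to $O(1)$, its maximum modulus on the unit torus is reached at a point whose coordinates are $x^2$-th roots of unity. There are at most $\exp(2x^\kappa\log x)$ such points. By Hoeffding's inequality and the Borel--Cantelli lemma, almost surely
$$\sup_t\bigg|\sum_{n\in\mathcal R,\,n\le x}\epsilon_nn^{-it}\bigg|\ll x^{(1+\kappa)/2}\log x .$$
We can therefore fix signs for which $\sum_{n\in\mathcal R}\epsilon_nn^{-s}$ converges for $\sigma>1/2$, and uniformly for $\sigma\ge\theta$. Let $a_1=1$, let $a_n=\epsilon_n$ for $n\in\mathcal R$ with $n\ge n_0$, and let $a_n=0$ otherwise. If $n_0$ is large, then $|F-1|\le1/2$ for $\sigma\ge\theta$.

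By Dickman's theorem, $\mathcal R$ has a density $\rho\in(0,1)$. By inclusion and exclusion, it has the same relative density in each non-empty set $\{n:[n]_y=m\}$. Since $|a_{[n]_y}|$ is constant on such a set, the upper limit in \eqref{main} is at least $\min(\rho,1-\rho)$ for every $y$.
\end{proof}

\begin{proposition}\label{ex2}
There is a sequence with $a_1=1$, $a_n\ll_\varepsilon n^\varepsilon$ and $\sum_{n\le x}|a_n|^2/n\ll\log x$ such that $F$ converges and has no zero for $\sigma>1/2$, but \eqref{main} fails for every $g$ of modulus $1$.
\end{proposition}

\begin{proof}
Take $F(s)=\prod_{p>2}\big(1+\sqrt2X_p(2p)^{-s}\big)$, so that $|a_n|^2\le\tau_2(n)$. Almost surely, both the product and its Dirichlet series converge for $\sigma>1/2$, and $F$ has no zero there. As $\sigma$ decreases to $1/2$,
$$\sum_n|a_n|^2n^{-2\sigma}=\prod_{p>2}\big(1+2^{1-2\sigma}p^{-2\sigma}\big)\asymp\frac1{2\sigma-1}.$$
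So $c=\limsup(\log x)^{-1}\sum_{n\le x}|a_n|^2/n$ is finite and positive. If $a_n\neq0$, then $v_2(n)$ is the number of odd prime factors of $n$; hence the support has density zero. For fixed $y$, the sequence $a_{[n]_y}$ is bounded. The upper limit in \eqref{main} is therefore at least $c$.
\end{proof}

\section{Conclusion}

We now collect the preceding propositions into the two main statements.

\begin{theorem}
Let $(a_n)_{n\ge1}$ be a bounded complex sequence with $a_1=1$. Suppose that $\sum a_nn^{-s}$ satisfies the Riemann hypothesis, or that it has the Bohr--Landau property. Then there is a completely multiplicative function $g$ of modulus $1$ such that
$$\lim_{y\to\infty}\ \limsup_{x\to\infty}\frac1{\log x}\sum_{n\le x}\frac1n\left|a_n-a_{[n]_y}\,g\!\left(\frac n{[n]_y}\right)\right|^2=0.$$
If the sequence is not null, then moreover $\sum_p|a_{pm}-g(p)a_m|^2/p<\infty$ for every $m\ge1$. The conclusion can fail if the absence of zeros is assumed only for $\sigma\ge\theta$, for any $\theta>1/2$, or if boundedness is replaced by $a_n\ll_\varepsilon n^\varepsilon$.
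\end{theorem}

\begin{proof}
Condition $Z$ holds by Proposition \ref{RH} or \ref{BLP}, so Propositions \ref{global} and \ref{fixed} apply. The last assertion is given by Propositions \ref{ex1} and \ref{ex2}.
\end{proof}

\begin{theorem}
Let $(a_n)$ be a complex automatic sequence with $a_1=1$. Then one of the following holds:
\begin{itemize}
\item[(i)] for some $\kappa>0$, there are only $O(x^{1-\kappa})$ integers $n\le x$ with $a_n\ne0$;
\item[(ii)] there is a Dirichlet character $\chi$ modulo some $q$ such that, if $S$ is the set of prime factors of $q$,
$$\sum_{n\ge1}\frac{a_n}{n^s}=L(s,\chi)\sum_{m\in\langle S\rangle}\frac{a_m}{m^s},$$
where the last series converges absolutely for $\sigma>0$ and has no zero for $\sigma>1/2$;
\item[(iii)] there are $\sigma>1/2$ and $c>0$ such that $N(\sigma,T)\ge cT$ for all large $T$.
\end{itemize}
In particular, outside case (i), the series satisfies the Riemann hypothesis if and only if (ii) holds and $L(s,\chi)$ satisfies the Riemann hypothesis.
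\end{theorem}

\begin{proof}
Suppose that (i) and (iii) fail. Then the sequence is not null, and $F$ has the Bohr--Landau property by Proposition \ref{adm}. Proposition \ref{BLP} gives condition $Z$. Proposition \ref{exact} gives the factorization, with $\chi$ regarded as a character modulo $q$. The second factor is $\Phi_S((p^{-s})_{p\in S})$, which has no zero for $\sigma>1/2$ by condition $Z$.
\end{proof}

For instance, the $\pm1$ paperfolding sequence is in case (ii), with series $(1-2^{-s})^{-1}L(s,\chi_{-4})$. The $\pm1$ Thue--Morse and Rudin--Shapiro sequences, normalized by $a_1=1$, are not constant on any infinite arithmetic progression, so they are in case (iii).

\section{Acknowledgement}

Several ideas used above come from earlier work. The passage from a Dirichlet series to a power series in many variables is due to Bohr, and Propositions \ref{RH}--\ref{adm} are variants of standard arguments. Proposition \ref{one} is in the spirit of the theorem of Marcinkiewicz \cite{Mar}, where a growth bound restricts the logarithm of a function without zeros. The idea of applying \cite{FH} and \cite{Fra} to an automatic sequence in order to find a character is taken from \cite{Li}. Proposition \ref{ex1} is a random version of the phenomenon found in \cite{BH}. For periodic sequences, the result of \cite{SW} is more precise than Theorem 2, since it produces zeros in every vertical strip between $1/2$ and $1$. Non-real zeros of the Thue--Morse Dirichlet series are studied in the recent preprint \cite{TM}.

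\end{document}
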